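# Finding the Lebesgue Points of Fourier Transforms through Minimax Splits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We apply the minimax splitting rule of Zhang and Luo (2025), which cuts a cell so as to minimize the risk of the worse child, to a problem of Müller, Ricci and Wright. If the Fourier transform of an $L^p$ function can be restricted to a surface, is almost every point of the surface a Lebesgue point of that transform? The best general result covered only exponents $p\le 2p_0/(p_0+1)$, given a restriction estimate at $p_0$.

We remove this loss, in every dimension and for every measure. An $L^p\to L^q(\mu)$ restriction estimate with $p<q$ implies the same estimate for the strong maximal function of $|\widehat f|$. It also implies that $\mu$-almost every point is a Lebesgue point of $\widehat f$. Both statements hold for $L^s$ averages with any $s<p'$, and this range is optimal for the maximal estimate.

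We also prove a converse. For every finite measure, restriction and the Lebesgue point property have the same critical exponent. On the sphere, the Lebesgue point property for all $p<2d/(d+1)$ is therefore equivalent to the restriction conjecture.

## 1 Introduction

For $f\in L^p(\mathbb R^d)$ with $1<p\le2$, the Fourier transform $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$ is defined only up to a null set. Restriction theory nevertheless assigns it values on curved surfaces and on some fractals (Tomas, 1975; Stein, 1993; Mockenhaupt, 2000). The tool is an estimate

$$\|\widehat f\|_{L^q(\mu)}\le K\|f\|_{p},\qquad f\in L^1\cap L^p, \tag{1.1}$$

where $\mu$ is a Borel measure carried by the set in question. By density, (1.1) defines a trace $\mathcal Rf\in L^q(\mu)$ for every $f\in L^p$.

This definition does not say whether the trace agrees with the values of $\widehat f$ near the surface. Müller, Ricci and Wright (2019) raised the *Lebesgue point problem*: does

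$$\lim_{r\to0}\frac1{|B(\xi,r)|}\int_{B(\xi,r)}|\widehat f(\eta)-\mathcal Rf(\xi)|\,d\eta=0 \tag{1.2}$$

hold for $\mu$-almost every $\xi$? For plane curves, where restriction holds for $p<4/3$, they proved (1.2) for $p<8/7$.

Without the absolute value, the question is well understood. After work on spheres by Vitturi (2022) and by Kovač and Oliveira e Silva (2021), Kovač (2019) showed that any estimate (1.1) with $p<q$ gives convergence of the *signed* averages. Bulj and Kovač (2024) extended this to averages with $d$ independent parameters.

The absolute value has been handled in two ways. The first writes $|\widehat f|^2$ as the transform of a convolution and applies Young's inequality. It works for any measure, but restriction at $p_0$ then yields (1.2) only for $p\le2p_0/(p_0+1)$. The second reopens the proof of a particular restriction theorem. It has succeeded for plane curves (Ramos, 2020; Fraccaroli, 2024), for the moment curve (Jesurum, 2022), and for the two-dimensional sphere with $p\le4/3$ (Ramos, 2022). To our knowledge, neither approach has passed $p=4/3$ for a curved hypersurface, although the Stein–Tomas exponent $2(d+1)/(d+3)$ tends to $2$ as $d$ grows.

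The difficulty is easiest to see in physical space. A signed average over a ball of radius $r$ mostly sees the part of $f$ within distance $1/r$ of the origin, so it behaves like a single truncation of $f$. An average of $|\widehat f|$ sees all of $f$, cut into pieces of size $1/r$. One must therefore control a whole partition, which may change with $\xi$.

We obtain this control from a device designed for regression trees. Zhang and Luo (2025) split each cell so that the larger of the two child risks is as small as possible. Because risk is superadditive, every cell at depth $k$ then carries at most $2^{-k}$ of the total, and this worst-cell bound controls a sum over all cells. We take the risk of a cell to be the $p$-th power of the norm of $f$ on it. The resulting partitions depend only on $f$, yet they control every partition into boxes, at every frequency. This gives the maximal estimate (Theorem 3.2) and the Lebesgue point theorem (Theorem 4.1), with no loss in $p$.

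Several ingredients have earlier sources. For an additive risk the minimax cut is a median cut, which is the device behind the lemma of Christ and Kiselev (2001). That lemma has variational (Oberlin et al., 2012), multi-parameter (Bulj and Kovač, 2024) and lattice (Mastyło and Sinnamon, 2024) forms, and Theorem 2.3 belongs to this family. Our system of partitions is a range tree in the sense of Bentley (1979). Lemma 3.1 rests on a multivariate $L^s$ form of Lemma 1 of Gallagher (1970). The step we add is to dominate the absolute averages pointwise by a variation over disjoint boxes, and to bound that variation from (1.1) alone.

## 2 Minimax partitions of physical space

This section builds the partitions and proves the estimate on which the rest of the paper depends.

- Section 2.1 defines the splitting rule for a general superadditive risk.
- Section 2.2 bounds the variation of the Fourier transform over disjoint boxes.
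- Section 2.3 explains why we use many coordinate schedules instead of a single cyclic one.

Proofs are collected in Appendix A. A *box* is a product of $d$ intervals, bounded or not, and $p'$ denotes the conjugate exponent of $p$. For $f\in L^1$ and a Borel set $A$, we write

$$F_A(\xi):=\int_Af(x)e^{-2\pi ix\cdot\xi}\,dx .$$

This is a continuous function of $\xi$.

### 2.1 Formulation of the splitting rule

**Definition 2.1.** Let $f\in L^1(\mathbb R^d)$. A *risk* for $f$ is a function $\varphi$ from Borel sets to $[0,\infty)$ with the following properties.

- (R1) $\varphi(A)+\varphi(B)\le\varphi(A\cup B)$ for disjoint $A$ and $B$.
- (R2) $\varphi(A_n)\to\varphi(A)$ whenever $\mathbf 1_{A_n}\to\mathbf 1_A$ almost everywhere.
- (R3) $\int_{A_n}|f|\to0$ whenever $\varphi(A_n)\to0$.

The main example is $\varphi(A)=\int_A|f|^p$ for $f\in L^1\cap L^p$. Risks that are not additive appear in Section 3.3.

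**The minimax cut.** Given a box $A$ and a coordinate $j$, put

$$\varphi_L(t)=\varphi(A\cap\{x_j<t\}),\qquad\varphi_R(t)=\varphi(A\cap\{x_j\ge t\}).$$

We cut $A$ at a point $t$ that minimizes $\max\{\varphi_L(t),\varphi_R(t)\}$. One minimizer is fixed for each pair $(A,j)$, and empty children are discarded.

By (R1) and (R2), the function $\varphi_L$ rises continuously from $0$ to $\varphi(A)$, while $\varphi_R$ falls continuously from $\varphi(A)$ to $0$. They are equal at some point, which is a minimizer, and there (R1) bounds both by $\varphi(A)/2$. Each child therefore has at most half the risk of its parent. This is the halving argument of Zhang and Luo (2025).

**The schedules.** Let $\mathbf k=(k_1,\dots,k_d)\in\mathbb N_0^d$ and $|\mathbf k|=k_1+\dots+k_d$. Starting from $\{\mathbb R^d\}$, cut every current cell along the first coordinate for $k_1$ rounds, then along the second for $k_2$ rounds, and so on. Call the resulting partition $\pi_{\mathbf k}$. By induction,

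$$\#\pi_{\mathbf k}\le2^{|\mathbf k|},\qquad\max_{A\in\pi_{\mathbf k}}\varphi(A)\le2^{-|\mathbf k|}\varphi(\mathbb R^d). \tag{2.1}$$

### 2.2 Variation bound

An arbitrary box can be assembled from boundedly many cells of each partition.

**Lemma 2.2.** *For every box $Q$ there are families $\mathcal A_{\mathbf k}(Q)\subseteq\pi_{\mathbf k}$, each consisting of at most $2^d$ cells contained in $Q$, such that*

$$F_Q(\xi)=\sum_{\mathbf k\in\mathbb N_0^d}\ \sum_{A\in\mathcal A_{\mathbf k}(Q)}F_A(\xi)\qquad\text{for every }\xi .$$

*The series converges absolutely.*

For $1<\rho<\infty$, define the *box variation*

$$V_\rho f(\xi):=\sup_{\mathcal Q}\Big(\sum_{Q\in\mathcal Q}|F_Q(\xi)|^\rho\Big)^{1/\rho},$$

where $\mathcal Q$ ranges over finite families of pairwise disjoint boxes. Countable families give the same supremum. The function $V_\rho f$ is lower semicontinuous, hence Borel.

**Theorem 2.3.** *Let $\varphi$ be a risk for $f\in L^1$, and let $1\le p<\min\{q,\rho\}$ with $q<\infty$. Suppose that*

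$$\|F_A\|_{L^q(\mu)}\le K\varphi(A)^{1/p}\qquad\text{for every box }A .$$

*Then, with $\theta=1/p-1/\min\{q,\rho\}$,*

$$\|V_\rho f\|_{L^q(\mu)}\le\frac{2^{d/\rho'}}{(1-2^{-\theta})^d}\,K\,\varphi(\mathbb R^d)^{1/p}.$$

To see the idea, take $q=\rho=2$ and $K=\varphi(\mathbb R^d)=1$. A partition into $N$ cells of risk at most $1/N$ satisfies $\sum_A\|F_A\|_{L^2(\mu)}^2\le N^{1-2/p}$. This decays geometrically in the depth exactly when $p<2$. A cut that left nearly all of the risk in one child would give no decay, and the minimax rule excludes such cuts.

### 2.3 Why one cyclic schedule is not enough

Zhang and Luo (2025) obtain their main bounds by cycling through the coordinates. Here that choice would cost a power of the number of cells.

**Example 2.4.** Let $f=\mathbf 1_{[0,1)^d}$ and $\varphi(A)=\int_A|f|^p$. The cyclic rule halves the sides of the cube in turn. At infinitely many depths, the box $\{x_1<1/3\}$ has on the order of $N^{1-1/d}$ maximal cells, where $N$ is the total number of cells at that depth. The factor $2^{d/\rho'}$ in Theorem 2.3 would then become $N^{(1-1/d)/\rho'}$. For $q=\rho=2$, the sum over depths would converge only for $p<2d/(2d-1)$. Using all the schedules $\mathbf k$ replaces this power of $N$ by a constant.

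## 3 Maximal restriction with absolute values

For $1\le s<\infty$ and $g\in L^s_{\rm loc}$, let

$$M_sg(\xi):=\sup_R\Big(\frac1{|R|}\int_R|g|^s\Big)^{1/s},$$

where $R$ ranges over all bounded boxes of positive volume centred at $\xi$. This strong maximal function is lower semicontinuous. Up to a dimensional constant, it dominates the corresponding maximal functions over balls and over axis-parallel ellipsoids.

### 3.1 From frequency averages to spatial partitions

**Lemma 3.1.** *Let $f\in L^1(\mathbb R^d)$ and $2\le s<\infty$. Then at every $\xi\in\mathbb R^d$,*

$$M_s\widehat f(\xi)\le(\pi/2)^d\,V_{s'}f(\xi).$$

The right-hand side involves $f$ only through the numbers $F_Q(\xi)$ at the single frequency $\xi$. When $\xi$ lies on the surface, these are exactly the quantities that (1.1) controls.

### 3.2 Maximal bound

Combining Lemma 3.1 with Theorem 2.3 gives our main estimate.

**Theorem 3.2.** *Let $1\le p<2$ and $p<q<\infty$, and let $\mu$ be a Borel measure on $\mathbb R^d$ satisfying (1.1). For every $1\le s<p'$ and every $f\in L^p$,*

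$$\|M_s\widehat f\|_{L^q(\mu)}\le\Big(\frac{3}{1-2^{-\theta}}\Big)^dK\,\|f\|_p,\qquad\theta=\frac1p-\max\Big\{\frac1q,\ \frac12,\ 1-\frac1s\Big\}.$$

The theorem assumes nothing about $\mu$ beyond (1.1). Conversely, its conclusion implies (1.1), since $|\widehat f|\le M_s\widehat f$ when $\widehat f$ is continuous.

**Example 3.3 (the range of $s$ is optimal).** Let $1<p<2$.

If $s>p'$, choose $d/p<a\le d/s'$ and $f(x)=(1+|x|^2)^{-a/2}$. Then $f\in L^p$, while $\widehat f(\xi)\asymp|\xi|^{a-d}$ near the origin. Hence $M_s\widehat f\equiv\infty$, and the estimate fails for every nonzero $\mu$.

If $s=p'$, take Lebesgue measure, for which (1.1) holds with $q=p'$. For a Gaussian $f$ we have $M_{p'}\widehat f(\xi)\gtrsim|\xi|^{-d/p'}$ on $|\xi|\ge1$. This function is not in $L^{p'}$.

### 3.3 Mixed norms

For $\mathbf p=(p_1,\dots,p_d)\in[1,2)^d$, let $\|f\|_{\mathbf p}$ be the iterated norm that takes $L^{p_1}$ in $x_1$, then $L^{p_2}$ in $x_2$, and so on. With $p=\max_ip_i$, the set function $\|f\mathbf 1_A\|_{\mathbf p}^p$ is superadditive but usually not additive. The minimax rule applies to it without change.

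**Theorem 3.4.** *Let $p=\max_ip_i<q<\infty$, and suppose that (1.1) holds with $\|f\|_{\mathbf p}$ in place of $\|f\|_p$. Then $\widehat f\in L^s_{\rm loc}$ for all $f\in L^{\mathbf p}$ and $s<p'$. Moreover, Theorem 3.2 and Theorem 4.1 below hold with $L^{\mathbf p}$ in place of $L^p$.*

## 4 Lebesgue points

### 4.1 The Lebesgue point theorem

We call $\xi$ a *strong $s$-Lebesgue point* of $g$, with value $c$, if

$$\frac1{|R|}\int_R|g-c|^s\to0\qquad\text{as }\operatorname{diam}R\to0,$$

where $R$ runs over boxes of positive volume containing $\xi$. The side lengths may shrink at unrelated rates. Such a point is in particular a Lebesgue point in the usual sense, with balls and $s=1$.

**Theorem 4.1.** *Let $1\le p<2$ and $p<q<\infty$, and let $\mu$ satisfy (1.1). For every $f\in L^p$, $\mu$-almost every $\xi$ is a strong $s$-Lebesgue point of $\widehat f$, with value $\mathcal Rf(\xi)$, for all $1\le s<p'$. In particular, (1.2) holds $\mu$-almost everywhere.*

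Interpolating (1.1) with the trivial $L^1\to L^\infty$ bound shows that the conclusion also holds for all smaller values of $p$.

### 4.2 A converse

The assumption $p<q$ can cost at most an endpoint. Say that a finite measure $\mu$ *admits restriction at $p$* if $\widehat{f_n}\to0$ in $\mu$-measure whenever $f_n\in L^1\cap L^p$ and $\|f_n\|_p\to0$. Any estimate (1.1), with any $q>0$, implies this property.

**Theorem 4.2.** *Let $\mu$ be a finite Borel measure and let $1<p_0\le2$.*

*(i) Suppose that $\mu$ admits restriction at $p_0$. Then for all $1\le p<p_0$ and $f\in L^p$, $\mu$-almost every point is a strong $s$-Lebesgue point of $\widehat f$ for all $s<p'$.*

*(ii) Suppose that, for every $f\in L^{p_0}$, $\mu$-almost every point is a Lebesgue point of $\widehat f$. Then $\mu$ admits restriction at $p_0$.*

*Consequently, the exponents in $[1,2]$ for which $\mu$ admits restriction, and those for which the Lebesgue point property holds, have the same supremum.*

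**Corollary 4.3.** *Let $\sigma$ be surface measure on $\mathbb S^{d-1}$, with $d\ge2$, and let $1<p_0\le2$. The following are equivalent.*

*(a) For every $p\in[1,p_0)$, estimate (1.1) holds with $\mu=\sigma$ and $q=1$.*

*(b) For every $p\in[1,p_0)$ and $f\in L^p$, $\sigma$-almost every point is a Lebesgue point of $\widehat f$.*

*The Lebesgue point property fails for every $p\in[2d/(d+1),2]$.*

For $p_0=2d/(d+1)$, statement (a) is the restriction conjecture for the sphere.

### 4.3 Comparison with earlier ranges

The table lists the exponents for which (1.2) holds almost everywhere. Each entry in the last column follows from Theorem 4.1 or Theorem 4.2(i) and the stated input.

| Measure | Restriction input | Earlier range | This paper |
|---|---|---|---|
| Any $\mu$ | $L^{p_0}\to L^q$ with $p_0<\min\{q,2\}$ | $p\le\frac{2p_0}{p_0+1}$ (Kovač, 2019) | $p\le p_0$ |
| $\mathbb S^{d-1}$, $d\ge4$ | $L^{2(d+1)/(d+3)}\to L^2$ (Stein–Tomas) | $p\le\frac{4(d+1)}{3d+5}$ (Kovač, 2019) | $p\le\frac{2(d+1)}{d+3}$ |
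| $\mathbb S^2$ | $L^p\to L^p$ for $p<22/15$ (Wang and Wu, 2024) | $p\le\frac43$ (Ramos, 2022) | $p<\frac{22}{15}$ |

Any stronger restriction theorem for the sphere transfers to the last column through Corollary 4.3. The bound $2p_0/(p_0+1)$, in contrast, never exceeds $4/3$.

**Example 4.4 (Strichartz spaces).** Let $2<a,b<\infty$ with $2/a+n/b=n/2$. The dual Strichartz estimate (see Keel and Tao, 1998) restricts the space-time Fourier transform from $L^{a'}_tL^{b'}_x(\mathbb R\times\mathbb R^n)$ to $L^2$ of the paraboloid, equipped with the lift of Lebesgue measure on $\mathbb R^n$. Theorem 3.4 applies with $p=\max\{a',b'\}<2=q$. For every $f$ in this space, almost every point of the paraboloid is thus a strong $2$-Lebesgue point of $\widehat f$.

## 5 Conclusion

We have shown that a restriction estimate with $p<q$ determines the pointwise behaviour of the Fourier transform near the surface, at the same exponents. The proof dominates absolute averages by a variation over disjoint boxes, then controls that variation with partitions whose worst cell loses half its risk at each cut. It uses no information about the measure other than the restriction estimate.

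Two endpoint questions remain. If $\mu$ admits restriction at its critical exponent only with $q\le p$, we do not know whether the Lebesgue point property holds at that exponent. We also do not know whether $s=p'$ is allowed for particular measures, such as surface measure on the sphere. We make no progress on the restriction conjecture itself.

## References

- Bentley, J. L. (1979). Decomposable searching problems. *Inform. Process. Lett.* 8.
- Bourgain, J. (1991). Besicovitch type maximal operators and applications to Fourier analysis. *Geom. Funct. Anal.* 1.
- Bulj, A. and Kovač, V. (2024). Multi-parameter maximal Fourier restriction. *J. Fourier Anal. Appl.* 30.
- Christ, M. and Kiselev, A. (2001). Maximal functions associated to filtrations. *J. Funct. Anal.* 179.
- Fraccaroli, M. (2024). Uniform maximal Fourier restriction for convex curves. *Ann. Mat. Pura Appl.*
- Gallagher, P. X. (1970). A large sieve density estimate near $\sigma=1$. *Invent. Math.* 11.
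- García-Cuerva, J. and Rubio de Francia, J. L. (1985). *Weighted Norm Inequalities and Related Topics*. North-Holland.
- Jesurum, M. (2022). Maximal operators and Fourier restriction on the moment curve. *Proc. Amer. Math. Soc.* 150.
- Keel, M. and Tao, T. (1998). Endpoint Strichartz estimates. *Amer. J. Math.* 120.
- Kovač, V. (2019). Fourier restriction implies maximal and variational Fourier restriction. *J. Funct. Anal.* 277.
- Kovač, V. and Oliveira e Silva, D. (2021). A variational restriction theorem. *Arch. Math.* 117.
- Mastyło, M. and Sinnamon, G. (2024). A Christ–Kiselev maximal theorem in quasi-Banach function lattices. Preprint.
- Mockenhaupt, G. (2000). Salem sets and restriction properties of Fourier transforms. *Geom. Funct. Anal.* 10.
- Müller, D., Ricci, F. and Wright, J. (2019). A maximal restriction theorem and Lebesgue points of functions in $\mathcal F(L^p)$. *Rev. Mat. Iberoam.* 35.
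- Oberlin, R., Seeger, A., Tao, T., Thiele, C. and Wright, J. (2012). A variation norm Carleson theorem. *J. Eur. Math. Soc.* 14.
- Ramos, J. P. G. (2020). Maximal restriction estimates and the maximal function of the Fourier transform. *Proc. Amer. Math. Soc.* 148.
- Ramos, J. P. G. (2022). Low-dimensional maximal restriction principles for the Fourier transform. *Indiana Univ. Math. J.* 71.
- Rudin, W. (1991). *Functional Analysis*, 2nd ed. McGraw-Hill.
- Stein, E. M. (1993). *Harmonic Analysis*. Princeton University Press.
- Tomas, P. A. (1975). A restriction theorem for the Fourier transform. *Bull. Amer. Math. Soc.* 81.
- Vitturi, M. (2022). A note on maximal Fourier restriction for spheres in all dimensions. *Glas. Mat.* 57.
- Wang, H. and Wu, S. (2024). Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities. arXiv:2411.08871.
- Zhang, Z. and Luo, H. (2025). Stabilizing the splits through minimax decision trees. arXiv:2502.16758.

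## Appendix A Proofs of main results

### A.1 Proofs of results in Section 2

**Proof of Lemma 2.2.**

*Step I: one coordinate.* Let $A=B\times\mathbb R\times\mathbb R^{d-j}$, where $B$ is a nonempty box in $\mathbb R^{j-1}$. After $n$ rounds of cuts along coordinate $j$, the set $A$ is partitioned into cells $B\times I\times\mathbb R^{d-j}$, each of risk at most $2^{-n}\varphi(A)$. At each depth the intervals $I$ partition $\mathbb R$, and these partitions are nested.

Fix an interval $J$. Select an interval $I$ if $I\subseteq J$ and either $I$ is the root or its parent is not contained in $J$. The selected intervals are pairwise disjoint.

Call an interval *straddling* if it meets $J$ without being contained in $J$. At each depth at most two intervals straddle, because only the first and last of those meeting $J$ can do so. The parent of a selected interval straddles, and a straddling interval has at most one child inside $J$. Hence at most two intervals are selected at each depth.

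Let $E$ be the part of $B\times J\times\mathbb R^{d-j}$ not covered by the selected cells. For every $n$, the set $E$ lies in the union of at most two straddling cells of depth $n$. Their risks tend to zero, so (R3) gives $\int_E|f|=0$.

*Step II: all coordinates.* Write $Q=J_1\times\dots\times J_d$. Apply Step I to $\mathbb R^d$ and $J_1$, along the first coordinate. Apply it again to each selected cell and $J_2$, along the second coordinate, and continue through all $d$ coordinates.

A final cell obtained at successive depths $k_1,\dots,k_d$ belongs to $\pi_{\mathbf k}$ and is contained in $Q$. Let $\mathcal A_{\mathbf k}(Q)$ consist of these cells. There are at most two choices at each stage, so $\#\mathcal A_{\mathbf k}(Q)\le2^d$.

The final cells are pairwise disjoint. They cover $Q$ apart from countably many sets on which $f=0$ almost everywhere. Since $f\in L^1$, the identity follows from countable additivity of the integral, and the series of absolute values is at most $\|f\|_1$. ∎

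**Proof of Theorem 2.3.**

*Step I: removing the supremum.* Fix $\xi$ and a finite family $\mathcal Q$ of disjoint boxes. We use Lemma 2.2, the triangle inequality in $\ell^\rho(\mathcal Q)$, and Hölder's inequality on each set $\mathcal A_{\mathbf k}(Q)$. This gives

$$\Big(\sum_{Q\in\mathcal Q}|F_Q(\xi)|^\rho\Big)^{1/\rho}\le2^{d/\rho'}\sum_{\mathbf k}\Big(\sum_{Q\in\mathcal Q}\ \sum_{A\in\mathcal A_{\mathbf k}(Q)}|F_A(\xi)|^\rho\Big)^{1/\rho}.$$

A cell is nonempty, so it lies in at most one $Q\in\mathcal Q$. Put $t=\min\{q,\rho\}$. Since the $\ell^\rho$ norm is at most the $\ell^t$ norm,

$$V_\rho f(\xi)\le2^{d/\rho'}\sum_{\mathbf k}S_{\mathbf k}(\xi),\qquad S_{\mathbf k}:=\Big(\sum_{A\in\pi_{\mathbf k}}|F_A|^t\Big)^{1/t}. \tag{A.1}$$

*Step II: using the worst-cell bound.* We apply Minkowski's inequality in $L^{q/t}(\mu)$, then the hypothesis, then (2.1):

$$\|S_{\mathbf k}\|_{L^q(\mu)}^t\le\sum_{A\in\pi_{\mathbf k}}\|F_A\|_{L^q(\mu)}^t\le K^t\,2^{|\mathbf k|}\big(2^{-|\mathbf k|}\varphi(\mathbb R^d)\big)^{t/p}.$$

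Thus $\|S_{\mathbf k}\|_{L^q(\mu)}\le K2^{-\theta|\mathbf k|}\varphi(\mathbb R^d)^{1/p}$. Insert this into (A.1) and use $\sum_{\mathbf k}2^{-\theta|\mathbf k|}=(1-2^{-\theta})^{-d}$. ∎

### A.2 Proofs of results in Section 3

**Proof of Lemma 3.1.** Put $\rho=s'\in(1,2]$. Up to its boundary, a box centred at $\xi$ has the form

$$R=\xi+\prod_{i=1}^d\Big[-\frac1{2\ell_i},\frac1{2\ell_i}\Big],\qquad\ell_i>0 .$$

Let $P=\prod_i[-\ell_i/2,\ell_i/2)$, so that $|R||P|=1$. Define $g(x)=f(x)e^{-2\pi ix\cdot\xi}$ and $h=g*\mathbf 1_P$. Then $h\in L^1\cap L^\infty$, and

$$h(z)=F_{z-P}(\xi),\qquad\widehat h(\eta)=\widehat f(\xi+\eta)\prod_{i=1}^d\frac{\sin(\pi\ell_i\eta_i)}{\pi\eta_i}.$$

For $\xi+\eta\in R$ we have $|\pi\ell_i\eta_i|\le\pi/2$, so the product is at least $(2/\pi)^d|P|$. The Hausdorff–Young inequality now gives

$$\Big(\frac1{|R|}\int_R|\widehat f|^s\Big)^{1/s}\le\Big(\frac\pi2\Big)^d|P|^{1/s-1}\|\widehat h\|_s\le\Big(\frac\pi2\Big)^d|P|^{-1/\rho}\|h\|_\rho .$$

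For $n\in\mathbb Z^d$, put $P_{z,n}=z+(n_1\ell_1,\dots,n_d\ell_d)-P$. The lattice translates of $P$ tile $\mathbb R^d$, so

$$\|h\|_\rho^\rho=\int_P\sum_{n\in\mathbb Z^d}|F_{P_{z,n}}(\xi)|^\rho\,dz .$$

Therefore

$$\Big(\frac1{|R|}\int_R|\widehat f|^s\Big)^{1/s}\le\Big(\frac\pi2\Big)^d\sup_z\Big(\sum_{n\in\mathbb Z^d}|F_{P_{z,n}}(\xi)|^\rho\Big)^{1/\rho}. \tag{A.2}$$

For fixed $z$ the boxes $P_{z,n}$ are pairwise disjoint, so the supremum is at most $V_\rho f(\xi)$. ∎

**Proof of Theorem 3.2 and of the maximal bound in Theorem 3.4.** We work with $\|\cdot\|=\|\cdot\|_{\mathbf p}$ and $p=\max_ip_i$, which includes $L^p$ as a special case. Since $M_s\le M_2$ for $s\le2$, and $2<p'$, we may assume $2\le s<p'$. Put $\rho=s'$, so that $p<\rho\le2$.

*Step I: the risk.* Let $f\in L^1\cap L^{\mathbf p}$ and $\varphi(A)=\|f\mathbf 1_A\|^p$. This is the iterated quasi-norm of $|f|^p\mathbf 1_A$ with exponents $p_i/p\le1$. The reverse Minkowski inequality for nonnegative functions, applied in each variable, gives (R1). Dominated convergence in each variable gives (R2).

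Hölder's inequality gives, for every bounded box $B$,

$$\int_B|u|\le C_B\|u\mathbf 1_B\|, \tag{A.3}$$

where $C_B$ depends only on $\mathbf p$ and the side lengths of $B$. Apply this to $u=f\mathbf 1_{A_n}$. Since $\int_{B^c}|f|$ is small for large $B$, (R3) follows.

*Step II: integrable functions.* The restriction estimate applied to $f\mathbf 1_A$ is the hypothesis of Theorem 2.3. That theorem and Lemma 3.1 give

$$\|M_s\widehat f\|_{L^q(\mu)}\le\Big(\frac\pi2\Big)^d\frac{2^{d/s}}{(1-2^{-\theta})^d}\,K\|f\| .$$

Here $\theta=1/p-1/\min\{q,s'\}$, as in the statement. Also $(\pi/2)2^{1/s}\le\pi/\sqrt2<3$. This proves the bound for $f\in L^1\cap L^{\mathbf p}$.

*Step III: general functions.* For $f\in L^1\cap L^{\mathbf p}$ and a bounded box $R$, combine (A.2), (A.3), the inequality $\rho\ge p$, and (R1). We obtain

$$\|\widehat f\|_{L^s(R)}\le C_R\sup_z\Big(\sum_n\|f\mathbf 1_{P_{z,n}}\|^p\Big)^{1/p}\le C_R\|f\|. \tag{A.4}$$

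Now let $f\in L^{\mathbf p}$ and $f_n=f\mathbf 1_{[-n,n]^d}$. Each $f_n$ is integrable by (A.3). Moreover $f_n\to f$ in $L^{\mathbf p}$, and hence as tempered distributions. By (A.4), $\widehat{f_n}$ converges in $L^s_{\rm loc}$, and its limit must be $\widehat f$.

It follows that $M_s\widehat f\le\liminf_nM_s\widehat{f_n}$ at every point. Fatou's lemma and $\|f_n\|\le\|f\|$ complete the proof. ∎

### A.3 Proofs of results in Section 4

**Proof of Theorem 4.1 and of the rest of Theorem 3.4.** Fix $s<p'$. Choose integrable functions $f_n$ with $\sum_n\|f-f_n\|^q<\infty$. The maximal bound and the definition of $\mathcal R$ give

$$\int\sum_n\Big(M_s(\widehat f-\widehat{f_n})^q+|\widehat{f_n}-\mathcal Rf|^q\Big)\,d\mu<\infty .$$

Hence, for $\mu$-almost every $\xi$, both $M_s(\widehat f-\widehat{f_n})(\xi)$ and $|\widehat{f_n}(\xi)-\mathcal Rf(\xi)|$ tend to zero.

Fix such a $\xi$. Any bounded box $R\ni\xi$ lies in a box centred at $\xi$ of volume at most $2^d|R|$. Since $\widehat{f_n}$ is continuous, the triangle inequality gives

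$$\limsup_{\operatorname{diam}R\to0}\Big(\frac1{|R|}\int_R|\widehat f-\mathcal Rf(\xi)|^s\Big)^{1/s}\le2^{d/s}M_s(\widehat f-\widehat{f_n})(\xi)+|\widehat{f_n}(\xi)-\mathcal Rf(\xi)|$$

for every $n$. The left-hand side is therefore zero. Taking a sequence $s\uparrow p'$ and using Hölder's inequality gives a single exceptional set for all $s<p'$. ∎

The remaining proofs use two classical results. Here $\mu$ is finite, and $L^0(\mu)$ carries the topology of convergence in measure.

**Nikishin's theorem** (García-Cuerva and Rubio de Francia, 1985, Chapter VI). *Let $1\le p\le2$, and let $T:L^p(\mathbb R^d)\to L^0(\mu)$ be linear and continuous. Then there is a function $w$, with $0<w\le1$ $\mu$-almost everywhere, such that*

$$\int_{\{|Tf|>\lambda\}}w\,d\mu\le\big(\|f\|_p/\lambda\big)^p\qquad\text{for all }f\in L^p,\ \lambda>0 . \tag{A.5}$$

**The Banach–Steinhaus theorem** (Rudin, 1991, Theorem 2.8). *The pointwise limit of a sequence of continuous linear maps from a Banach space to a topological vector space is continuous.*

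**Proof of Theorem 4.2.** (i) The case $p=1$ is immediate, since $\widehat f$ is then continuous. Let $1<p<p_0$.

By assumption, $f\mapsto\widehat f$ extends to a continuous linear map $L^{p_0}\to L^0(\mu)$. Take $w$ from (A.5) and put $d\nu=w\,d\mu$. With respect to $\nu$, the Fourier transform is of weak type $(p_0,p_0)$ and of type $(1,\infty)$.

Choose $\tau\in(0,1)$ with $1/p=1-\tau+\tau/p_0$, and set $q=p_0/\tau$. Then $p<p_0<q<\infty$. The Marcinkiewicz interpolation theorem gives (1.1) for $\nu$ with these exponents, first for integrable simple functions. It extends to $L^1\cap L^p$ by approximation in both norms and Fatou's lemma. Now apply Theorem 4.1 to $\nu$, which has the same null sets as $\mu$.

(ii) Let $T_nf(\xi)$ be the average of $\widehat f$ over $B(\xi,1/n)$. By the Hölder and Hausdorff–Young inequalities, $\sup_\xi|T_nf(\xi)|\le C_n\|f\|_{p_0}$. So each $T_n:L^{p_0}\to L^0(\mu)$ is continuous.

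By assumption, $T_nf$ converges $\mu$-almost everywhere, and hence in measure, for every $f\in L^{p_0}$. The limit operator is continuous by the Banach–Steinhaus theorem. On $L^1\cap L^{p_0}$ it equals $\widehat f$, so $\mu$ admits restriction at $p_0$.

The equality of the two suprema follows from (i) and (ii), since both properties hold at $p=1$. ∎

**Proof of Corollary 4.3.** Theorem 4.2(i), applied at each exponent below $p_0$, shows that (a) implies (b).

Conversely, suppose that the Lebesgue point property holds at some $p\in(1,2]$. By Theorem 4.2(ii) and Nikishin's theorem, (A.5) holds for $\sigma$, with $Tf=\widehat f$ on $L^1\cap L^p$.

We now average over rotations, a standard step in restriction theory (see Bourgain, 1991). Applying (A.5) to $f\circ U$, with $U\in O(d)$, gives

$$\int_{\{|\widehat f|>\lambda\}}w(U^{-1}\xi)\,d\sigma(\xi)\le\big(\|f\|_p/\lambda\big)^p .$$

Integrating in $U$ against Haar measure replaces $w$ by its mean over the sphere, which is a positive constant. Thus $\sigma\{|\widehat f|>\lambda\}\le C(\|f\|_p/\lambda)^p$. Since $p>1$ and $\sigma$ is finite, it follows that

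$$\|\widehat f\|_{L^1(\sigma)}\le C'\|f\|_p .$$

The case $p=1$ is trivial, so (b) implies (a).

Finally, the last estimate gives $|\int f\,\widehat\sigma\,dx|=|\int\widehat f\,d\sigma|\le C'\|f\|_p$, so that $\widehat\sigma\in L^{p'}$. By the Bessel asymptotics of $\widehat\sigma$ (Stein, 1993, Chapter VIII), this holds only if $p'>2d/(d-1)$. Hence the Lebesgue point property at $p$ forces $p<2d/(d+1)$. ∎
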